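# Which Hodge numbers are derived invariants in positive characteristic?

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every characteristic $p>0$ and every dimension $n\ge3$, we realize each element of an explicit lattice of rank $\binom n2-1$ as the difference of the Hodge diamonds of two derived equivalent varieties. For threefolds with $p\ge3$, these are all the possible differences. We construct derived equivalent fourfolds with different $\chi(\mathcal O)$ for every $p$. In contrast, we prove that the Chern number $c_1c_{n-1}$ is a derived invariant for $p\ge n+2$ and in characteristic zero. This determines all derived invariant linear combinations of Hodge numbers for $p\ge n+2$. With recent results of Abuaf, it also gives the derived invariance of the Hodge numbers of complex fivefolds.

## 1. Introduction

Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$. Derived equivalences are $k$-linear equivalences $D^b(X)\cong D^b(Y)$ between connected smooth projective varieties. For $X$ of dimension $n$, put $h^{i,j}=\dim H^j(X,\Omega^i_X)$ and
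$$h_X=\sum h^{i,j}x^iy^j,\qquad hh_m=\sum_{i-j=m}h^{i,j},\qquad LW=\sum(-1)^{i+j}\Big(i-\frac n2\Big)^2h^{i,j}.$$
Riemann–Roch gives the Libgober–Wood identity $LW=\frac n{12}c_n+\frac16c_1c_{n-1}$ [LW].

### Previous results

In characteristic $p$, the following was known.

* The sums $hh_m$ are derived invariants if $p\ge n$ (see [AV]).
* Antieau and Bragg proved the invariance of all Hodge numbers for $n\le2$, and of all $\chi(\Omega^i)$ for $n=3$ [AnB, Thms. 1.3 and 5.33].
* Addington and Bragg found, with computer assistance, a pair of derived equivalent threefolds in characteristic $3$ with different Hodge numbers [AB]. They asked whether 14 or 15 linear relations hold among the Hodge numbers of derived equivalent threefolds for $p\ge3$.
* Petrov gave examples with different $h^{0,3}$ for every $p$, in dimension at least $8$ [AB, App. B].

In all these examples the numbers $\chi(\Omega^i)$ agree.

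Over $\mathbf C$, Hodge numbers are derived invariants for $n\le4$ [PS, Ab1, An], and for fivefolds with trivial canonical bundle [Ab2]. For arbitrary fivefolds, [Ab2, Ab3] leave only $h^{1,1}$ and $h^{2,2}$ undetermined.

### New results

Let $\Lambda_n$ be the group of polynomials $\delta=\sum_{0\le i,j\le n}\delta^{i,j}x^iy^j\in\mathbf Z[x,y]$ satisfying
$$\delta^{i,j}=\delta^{n-i,n-j},\qquad \delta^{0,0}=0,\qquad \sum_{i-j=m}\delta^{i,j}=0\ \ \forall m,\qquad \sum_j(-1)^j\delta^{i,j}=0\ \ \forall i .$$

**Theorem A.** *Let $p$ be any prime, $n\ge3$ and $\delta\in\Lambda_n$. There is an abelian scheme $X$ over a smooth projective curve, with $\dim X=n$, whose dual abelian scheme $\widehat X$ satisfies*
$$D^b(X)\cong D^b(\widehat X),\qquad h_X-h_{\widehat X}=\delta .$$

**Corollary 1.** *(a) For every $p$ and all $a,b\in\mathbf Z$, there are derived equivalent threefolds whose Hodge numbers differ by*
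$$(\delta^{i,j})=\begin{pmatrix}0&a&a&0\\ b&0&-a-b&-a\\ -a&-a-b&0&b\\ 0&a&a&0\end{pmatrix}.$$
*For $p\ge3$ no other differences occur, so the number of relations is exactly 14.*

*(b) For every $p$ and every $n\ge4$, the only Hodge numbers that are derived invariants of $n$-folds are $h^{0,0},h^{n,0},h^{0,n},h^{n,n}$.*

The pair in [AB] has $p=3$ and $a=b=1$.

**Theorem B.** *For every $p$ and every $n\ge4$, there are derived equivalent $n$-folds $X,M$ with $\chi(\mathcal O_X)\neq\chi(\mathcal O_M)$.*

**Theorem C.** *In characteristic $p\ge n+2$, and in characteristic $0$, the Chern number $c_1c_{n-1}$ is a derived invariant of $n$-folds. Hence so is $LW$.*

**Theorem D.** *Let $n\ge3$ and $p\ge n+2$. A $\mathbf Q$-linear combination of Hodge numbers is a derived invariant of $n$-folds over $k$ if and only if, modulo Serre duality, it is a linear combination of $h^{0,0}$, the $hh_m$, and $LW$.*

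**Corollary 2.** *Derived equivalent smooth projective complex fivefolds have the same Hodge numbers.*

Corollary 2 uses the preprints [Ab2, Ab3]; nothing else here depends on them. For $n\ge4$ we do not decide the invariance of $LW$ when $p<n+2$. We also do not decide the invariance of the $hh_m$ when $p<n$.

## 2. Proof of Theorem A

Like Petrov, we compare an abelian scheme with its dual. Our families are twisted versions of Moret-Bailly's pencil [MB]. We often omit tensor signs.

### 2.1. Generators of $\Lambda_n$

Put $N=n-3$. For $\varepsilon\in\{-1,0,1\}^N$, let $w_\varepsilon$ be the product with one factor $x$, $1+xy$ or $y$ for each entry $-1$, $0$ or $1$ respectively.

**Lemma 2.1.** *Every $\delta\in\Lambda_n$ can be written, with $a_\varepsilon,b_\varepsilon\in\mathbf Z$, as*
$$\delta=(1-xy)(1+y)\sum_\varepsilon\big[a_\varepsilon(yw_\varepsilon-x^2w_{-\varepsilon})+b_\varepsilon(xw_\varepsilon-xy\,w_{-\varepsilon})\big].\tag{1}$$

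*Proof.* Since $\delta(x,1/x)=\delta(x,-1)=0$, we have $\delta=(1-xy)(1+y)Q$, with $Q\in\mathbf Z[x,y]$ of bidegree at most $(N+2,N+1)$. Put $Q^*=x^{N+2}y^{N+1}Q(1/x,1/y)$. The other conditions on $\delta$ say that $Q^*=-Q$ and $Q(0,0)=0$. No monomial is fixed by $*$, so $\Lambda_n$ has rank $\binom n2-1$.

Each $*$-orbit of monomials other than $\{1,1^*\}$ contains some $x^iy^j$ with $i\ge1$ and $j\le N$. Hence $Q=xR-(xR)^*$ with $R$ of bidegree at most $(N+1,N)$. We have $(xw_\varepsilon)^*=xy\,w_{-\varepsilon}$ and $(x^2w_{-\varepsilon})^*=yw_\varepsilon$. It therefore suffices to show that the $\mathbf Z$-span $U_N$ of the $w_\varepsilon$ and $xw_\varepsilon$ contains every such $R$.

This is clear for $N=0$, and $U_{N+1}=xU_N+yU_N+(1+xy)U_N$. By induction, the first two summands contain all the required monomials except $1$ and $x^{N+2}y^{N+1}$. These two are then obtained from $1+xy$ and $(1+xy)x^{N+1}y^N$. ∎

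### 2.2. The base curve

The next lemma is a weighted Godeaux–Serre construction.

**Lemma 2.2.** *Let $\Gamma$ be a finite abelian group of order prime to $p$, let $\psi\in\Gamma$, and let $f_1,f_2:\Gamma\to\mathbf Z$ be functions. There exist a connected smooth projective curve $B$, a homomorphism $\Gamma\to\operatorname{Pic}B$, a line bundle $L$ of positive degree, and integers $\kappa_1,\kappa_2$ such that $L^{-1}$ is a subbundle of $\mathcal O\oplus\psi$ and*
$$h^0(B,L^{p^i}\eta)=\kappa_i+f_i(\eta)\qquad(\eta\in\Gamma,\ i=1,2).$$

*Proof.* We build a polynomial ring $R$ graded by $\mathbf Z\times\Gamma$. Start with variables $u,v$ of degrees $(1,1)$ and $(1,\psi)$. For $\kappa_1\gg0$, adjoin at least two variables of each degree $(p,\eta)$, so that $\dim R_{p,\eta}=\kappa_1+f_1(\eta)$. For $\kappa_2\gg0$, adjoin variables of the degrees $(p^2,\eta)$, so that $\dim R_{p^2,\eta}=\kappa_2+f_2(\eta)$.

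The group $G=\operatorname{Hom}(\Gamma,k^*)$ acts on $P=\operatorname{Proj}R$. The charts $D_+(u)$ and $D_+(v)$ are affine spaces. On each, every $g\ne1$ acts diagonally with at least two eigenvalues different from $1$. So the free locus $P^\circ\subset D_+(u)\cup D_+(v)$ is smooth, and its complement in $P$ has codimension at least $2$.

Embed $P/G$ using $R_d^G$, with $d>p^2$ sufficiently divisible. By Bertini, a general one-dimensional linear section is a smooth curve $B\subset P^\circ/G$. Its preimage $C=\operatorname{Proj}\bar R$ is an étale $G$-torsor over $B$. The ring $\bar R$ is a two-dimensional complete intersection, so it has depth $2$. Therefore
$$H^0(C,\mathcal O(m))=\bar R_m=R_m\qquad(m<d).$$
In particular $C$ is connected.

Send $\eta\in\Gamma$ to the $\eta$-eigensheaf of the direct image of $\mathcal O_C$. Let $L$ be the descent of the ample line bundle $\mathcal O_C(1)$. Then $H^0(B,L^m\eta)=R_{m,\eta}$ for $m<d$. The sections $u\in H^0(L)$ and $v\in H^0(L\psi)$ have no common zero, which gives the subbundle. ∎

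Put $(r,e)=(2,4)$ if $p$ is odd, and $(r,e)=(3,3)$ if $p=2$. Note that $r\mid p+1$. Take $\Gamma=\mathbf Z/r\times(\mathbf Z/e)^N$, with generators $\psi,\eta_1,\dots,\eta_N$. The elements $\eta^\varepsilon=\prod\eta_i^{\varepsilon_i}$ are distinct. Given $\delta$ as in (1), apply Lemma 2.2 with
$$f_1(\eta^\varepsilon)=a_\varepsilon,\qquad f_2(\eta^\varepsilon)=b_\varepsilon,$$
and with $f_1=f_2=0$ elsewhere.

### 2.3. The abelian schemes

Over $k$ there is a supersingular elliptic curve $E$ with an automorphism of order $r$. There is also an elliptic curve with an automorphism of order $e$. These automorphisms act faithfully on the Lie algebras. Twisting by the torsors attached to $\psi$ and $\eta_i$ gives elliptic schemes $E_\psi$ and $E_i$ over $B$, with Lie algebras $\psi$ and $\eta_i$. Elliptic schemes are self-dual.

For a line bundle $V$, let $\alpha(V)$ be the kernel of the Frobenius $V\to V^p$ of the additive group of $V$. Its Cartier dual is $\alpha(V^{-1})$. Suppose $A'\to A''$ is an isogeny with kernel $\alpha(V)$. Computing the Lie complex of $\alpha(V)$ from its two smooth resolutions gives an exact sequence
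$$0\to V\to\operatorname{Lie}A'\to\operatorname{Lie}A''\to V^p\to0.\tag{2}$$

Let $A_0=E\times E_\psi$. Its Lie algebra $\mathcal O\oplus\psi$ has zero $p$-operation, so the subbundle $L^{-1}$ defines a subgroup $\alpha(L^{-1})\subset A_0$. Put $A_1=A_0/\alpha(L^{-1})$.

The relative Frobenius of $A_0$ factors through an isogeny $A_1\to A_0^{(p)}$ with kernel $\alpha(L\psi)$. Dualizing gives $\widehat A_1=A_0^{(p)}/\alpha(L^{-1}\psi^{-1})$. We have $\det\operatorname{Lie}A_0^{(p)}=\psi^p=\psi^{-1}$, so (2) gives
$$0\to L\psi\to\operatorname{Lie}A_1\to L^{-p}\to0,\qquad 0\to L\to\operatorname{Lie}\widehat A_1\to L^{-p}\psi\to0 .$$

Let $A$ be the pullback of $A_1$ by the absolute Frobenius of $B$. Put $\mathfrak a=\operatorname{Lie}A$ and $\mathfrak b=\operatorname{Lie}\widehat A$. Then
$$0\to L^p\psi^{-1}\to\mathfrak a\to L^{-p^2}\to0,\qquad 0\to L^p\to\mathfrak b\to L^{-p^2}\psi^{-1}\to0 .$$
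In particular $\det\mathfrak a\cong\det\mathfrak b$. Line bundles of negative degree have no sections, so
$$\begin{aligned}h^0(\mathfrak b\,\eta^\varepsilon)-h^0(\mathfrak a\,\eta^\varepsilon)&=h^0(L^p\eta^\varepsilon)-h^0(L^p\psi^{-1}\eta^\varepsilon)=a_\varepsilon,\\ h^0(\mathfrak a^\vee\eta^\varepsilon)-h^0(\mathfrak b^\vee\eta^\varepsilon)&=h^0(L^{p^2}\eta^\varepsilon)-h^0(L^{p^2}\psi\,\eta^\varepsilon)=b_\varepsilon.\end{aligned}\tag{3}$$

Define $X=A\times_BE_1\times_B\dots\times_BE_N$. Its dual is $\widehat X=\widehat A\times_BE_1\times_B\dots\times_BE_N$. Both are smooth projective $n$-folds. They are derived equivalent by Mukai's theorem for abelian schemes [Muk, Thm. 1.1].

### 2.4. Their Hodge numbers

Each $E_i$ is a Frobenius pullback, because $p$ is invertible modulo $e$. So $\pi:X\to B$ is the Frobenius pullback of some $X_0\to B$. The map $\Omega^1_X\to\Omega^1_{X/X_0}=\pi^*\Omega^1_B$ splits the cotangent sequence, giving
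$$\Omega^1_X\cong\pi^*\big(\Omega_B^1\oplus(\operatorname{Lie}X)^\vee\big).$$
Also $R^j\pi_*\mathcal O_X=\bigwedge^j\operatorname{Lie}\widehat X$, and Leray spectral sequences of coherent sheaves degenerate over a curve.

For a bundle $F$ on $B$, put
$$\lambda_tF=\sum_it^i\textstyle\bigwedge^iF,\qquad \displaystyle\Theta(F)=\sum_{i,j\in\{0,1\}}h^j(B,F\otimes\Omega_B^i)\,x^iy^j .$$
Extend $\Theta$ linearly over $\mathbf Z[x,y]$ to formal combinations of bundles, using only direct sum relations. Then
$$h_X=\Theta\big(\lambda_x(\operatorname{Lie}X)^\vee\cdot\lambda_y\operatorname{Lie}\widehat X\big),$$
and symmetrically for $\widehat X$.

The elliptic factors contribute $\prod_i(1+x\eta_i^{-1})(1+y\eta_i)=\sum_\varepsilon w_\varepsilon\eta^\varepsilon$. The bundles $\mathfrak a,\mathfrak b$ have rank two and the same determinant. Using $F^\vee\cong F\otimes(\det F)^{-1}$ for each of them, we find
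$$\lambda_x\mathfrak a^\vee\,\lambda_y\mathfrak b-\lambda_x\mathfrak b^\vee\,\lambda_y\mathfrak a=(1-xy)\big[x(\mathfrak a^\vee-\mathfrak b^\vee)+y(\mathfrak b-\mathfrak a)\big].$$
By (3), Riemann–Roch and Serre duality on $B$,
$$\Theta\big((\mathfrak a^\vee-\mathfrak b^\vee)\eta^\varepsilon\big)=(1+y)(b_\varepsilon-xa_{-\varepsilon}),\qquad\Theta\big((\mathfrak b-\mathfrak a)\eta^\varepsilon\big)=(1+y)(a_\varepsilon-xb_{-\varepsilon}).$$
Substituting shows that $h_X-h_{\widehat X}$ is the right side of (1). This proves Theorem A. ∎

## 3. Proof of Theorem B

Products with $\mathbf P^{n-4}$ reduce us to $n=4$. We first show that, for suitable abelian surface fibrations, $\chi(\mathcal O)$ of the dual fibration is the self-intersection of the zero section. We then construct a fibration whose own $\chi(\mathcal O)$ is a different number.

### 3.1. Duals of good fibrations

Let $S$ be a smooth projective surface and $D\subset S$ a smooth divisor. A *good fibration* is a flat morphism $\pi:X\to S$ from a smooth projective fourfold, with a section $\Sigma$, satisfying the following conditions.

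* **(G1)** Over $S\setminus D$ it is an abelian scheme.
* **(G2)** Each geometric fibre over $D$ is a cycle $V_1\cup\dots\cup V_m$, with $m\ge3$, of $\mathbf P^1$-bundles over ordinary elliptic curves. Here $V_i$ meets only $V_{i\pm1}$, along two disjoint sections. Along these double curves, $X$ is étale locally $\{xy=t\}\subset\mathbf A^3\times S$, where $t$ is a local equation of $D$.
* **(G3)** $\omega_X$ is pulled back from $S$.

The section lies in the smooth locus of $\pi$. Write $\mathcal N_X$ for its normal bundle.

For a fibre as in (G2), the normalization sequence gives
$$0\to k\to H^1(\mathcal O_{X_s})\to\ker\Big(\bigoplus H^1(\mathcal O_{V_i})\to\bigoplus H^1(\mathcal O_{V_i\cap V_{i+1}})\Big)\to0.\tag{4}$$
Each individual restriction map is an isomorphism of lines. So $h^1(\mathcal O_{X_s})\le2$, and Frobenius is bijective on $H^1(\mathcal O_{X_s})$ by ordinarity. The chain obtained by normalizing one double curve similarly has $h^1(\mathcal O)=1$.

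We use the following criterion, in the form given in [AB, Thm. 3.4].

**Theorem (Bridgeland–Maciocia [BM]).** *Let $X$ be smooth projective and $M$ irreducible projective, both of dimension $n$. Let $P$ be a sheaf on $X\times M$, flat over $M$. Suppose that:*

* *$\operatorname{Hom}(P_y,P_y)=k$, and $\operatorname{Hom}(P_y,P_{y'})=0$ for $y\ne y'$;*
* *$P_y\otimes\omega_X\cong P_y$, and the Kodaira–Spencer maps are injective;*
* *the locus of $(y,y')$ with $\operatorname{Ext}^*(P_y,P_{y'})\ne0$ has dimension at most $n+1$.*

*Then $M$ is smooth, and $P$ induces an equivalence $D^b(X)\cong D^b(M)$.*

**Proposition 3.1.** *For a good fibration $X\to S$, there is a smooth projective fourfold $\rho:M\to S$, equal to the dual abelian scheme over $S\setminus D$, with*
$$D^b(M)\cong D^b(X),\qquad R^i\rho_*\mathcal O_M\cong\textstyle\bigwedge^i\mathcal N_X,\qquad\chi(\mathcal O_M)=c_2(\mathcal N_X).$$

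*Proof.* **Step 1: the moduli space.** Following [AB, §3], let $\varpi:\widetilde X\to X$ be the blow-up of $\Sigma$, with exceptional divisor $E$. Choose $H$ with $\varpi^*H-E$ ample. The pullback of a numerically trivial line bundle on a smooth fibre has Hilbert polynomial $cm^2-\binom{m+1}2$, with $c\in\mathbf Z$.

The values of this polynomial at $m=\pm1$ differ by $1$. Hence semistable sheaves with this polynomial on the fibres of $\widetilde X\to S$ are stable, and their moduli space is projective over $S$ and fine ([La], [HL, §4.6]). Let $M$ be the closure in it of the dual abelian scheme over $S\setminus D$. This is an integral projective fourfold. It carries a universal sheaf $\widetilde P$ on $\widetilde X\times_SM$.

**Step 2: the limit sheaves.** Let $y\in M(k)$ lie over $s\in D$. Choose an arc $\operatorname{Spec}k[[\tau]]\to M$ centred at $y$, with generic point over $S\setminus D$. Let $\mathcal X$ and $\mathcal F$ be the pullbacks of $\widetilde X$ and $\widetilde P$ to the arc.

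The scheme $\mathcal X$ is normal. The sheaf $\mathcal F$ is flat over $k[[\tau]]$, with invertible generic fibre and pure special fibre. So it is torsion-free and $S_2$, hence reflexive of rank one. In particular it is invertible away from the double curves, where $\mathcal X$ is regular. Its degree on the exceptional line is zero by specialization.

At a point of a double curve, the completed local ring of $\mathcal X$ is
$$k[[\tau,x_1,x_2,z]]/(x_1x_2-\tau^e)$$
for some $e\ge1$. This is a transversal $A_{e-1}$ singularity, and its rank one reflexive modules are the ideals $(x_1,\tau^a)$ with $0\le a<e$. For $a=0$ the module is free. For $a>0$ its reduction modulo $\tau$ is the direct sum of the structure sheaves of the two branches.

Thus $\widetilde P_y$ fails to be invertible exactly along a union of double curves. Its endomorphism sheaf is the structure sheaf of the partial normalization of $\widetilde X_s$ along these curves, and $\widetilde P_y$ is invertible there. Stable sheaves are indecomposable, so at most one double curve is normalized.

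By (4), the finitely many surfaces that arise have Picard schemes of dimension at most $2$. So the closed points of $M_s$ are covered by countably many families of dimension at most $2$. The same holds after extending $k$ to an uncountable algebraically closed field. Therefore
$$\dim M_s\le2.\tag{5}$$

Moreover $\widetilde P$ is invertible near $E\times_SM$ and trivial on the exceptional lines. It is therefore the pullback of an $M$-flat sheaf $P$ on $X\times_SM$ that is invertible near $\Sigma\times_SM$.

**Step 3: the equivalence.** We check the criterion. The conditions on $\operatorname{Hom}$ follow from stability, and $P_y\otimes\omega_X\cong P_y$ follows from (G3).

Suppose that $v\in T_yM$ induces the trivial deformation of $P_y$, where $y$ lies over $s$. A function $f\in\mathfrak m_s$ acts on this deformation as $\epsilon\,v(\rho^*f)$, where $\epsilon^2=0$. It acts on the trivial deformation as zero. So $v$ is tangent to $M_s$. Since $M_s$ is a subscheme of a fine moduli space, $v=0$.

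Sheaves on different fibres have no Ext groups between them. The same holds for distinct numerically trivial line bundles on one abelian fibre, whose normal bundle is trivial. So the Ext locus lies in the union of the diagonal and the part of $M\times_SM$ over $D$. By (5) its dimension is at most $5$. Hence $M$ is smooth, and $P$ gives an equivalence $\Psi:D^b(X)\to D^b(M)$.

**Step 4: the direct images.** The object $\Psi(\mathcal O_\Sigma)=P|_{\Sigma\times_SM}$ is a line bundle. Also $\Psi$ commutes with tensoring by objects of $D^b(S)$. Naturally in $K\in D^b(S)$, we get
$$\operatorname{Hom}(K,R\rho_*\mathcal O_M)=\operatorname{Hom}(\pi^*K\otimes\mathcal O_\Sigma,\mathcal O_\Sigma)=\operatorname{Hom}\big(K,R\pi_*R\mathcal Hom(\mathcal O_\Sigma,\mathcal O_\Sigma)\big).$$
By Yoneda, $R^i\rho_*\mathcal O_M\cong\mathcal Ext^i(\mathcal O_\Sigma,\mathcal O_\Sigma)=\bigwedge^i\mathcal N_X$.

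Finally, Riemann–Roch shows that for a rank two bundle $\mathcal N$ and a line bundle $\mathcal L$ on a surface,
$$\sum_i(-1)^i\chi\big(\mathcal L\otimes\textstyle\bigwedge^i\mathcal N\big)=c_2(\mathcal N).\tag{6}$$
This gives $\chi(\mathcal O_M)=c_2(\mathcal N_X)$. ∎

### 3.2. A self-dual good fibration

**Lemma 3.2.** *There is a good fibration $\pi:J\to S$ such that, with $\mathcal H=R^1\pi_*\mathcal O_J$:*

1. *$\mathcal H\cong\mathcal N_J$ and $R^i\pi_*\mathcal O_J\cong\bigwedge^i\mathcal H$;*
2. *$c_1(\mathcal H)^2=2c_2(\mathcal H)>0$;*
3. *Frobenius is nonzero on every $H^1(\mathcal O_{J_s})$, and is bijective for $s$ in a dense open set $U\supset D$.*

*Proof.* Fix an odd prime $\ell\ne p$. Let $\mathcal M$ be the normalization of $\overline{\mathcal M}_2$ in a component of the moduli space of genus two curves with level $\ell$ structure. It is a normal projective threefold carrying a stable curve [dJ, 2.24]. Let $\lambda_1,\lambda_2$ be the Chern classes of its Hodge bundle $\mathbb E$.

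Let $A_2^*=A_2\sqcup A_1\sqcup A_0$ be the minimal compactification of the moduli space of principally polarized abelian surfaces [FC, V.2]. Here $A_1$ is the $j$-line and $A_0$ is a point. The generically finite Torelli morphism $\varphi:\mathcal M\to A_2^*$ records the abelian part of the generalized Jacobian. Embed $A_2^*$ in projective space so that $\mathcal O(1)$ pulls back to a positive multiple of $\lambda_1$.

The locus $\Delta=\varphi^{-1}(A_1)_{\rm red}$ parametrizes curves with exactly one nonseparating node. The local monodromy on $\ell$-torsion there is generated by a transvection of order $\ell$. By Abhyankar's lemma, $\mathcal M$ is smooth along $\Delta$, and $\Delta$ is étale over the corresponding smooth boundary locus of $\overline{\mathcal M}_2$. The node has smoothing parameter $t^\ell$, where $t$ is a local equation of $\Delta$. The boundary locus is étale covered by the universal elliptic curve, so $\varphi:\Delta\to A_1$ is smooth over $j\ne0,1728$.

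Take a general hyperplane $\Pi$. It is transverse to $A_1$, and it avoids the following finite set: the point $A_0$, the superspecial points of $A_2$, and the points of $A_1$ that are supersingular or have $j\in\{0,1728\}$. So $\varphi^{-1}(\Pi)$ is smooth along $\Delta$ and transverse to it.

Since $\lambda_1^3>0$, some component $S_0$ of $\varphi^{-1}(\Pi)$ has $\lambda_1^2\cdot S_0>0$. Its generic curve is ordinary because $\Pi$ is general. Let $S\to S_0$ be a resolution that is an isomorphism over the smooth locus, and let $D$ be the preimage of $\Delta$.

Let $\bar J\to S$ be the canonically polarized degree zero compactified Jacobian. For our curves, all semistable rank one sheaves are stable and are invertible at separating nodes. The standard description [OS, CKV] is as follows.

* $\bar J$ is flat and projective over $S$, and its relative smooth locus is the generalized Jacobian.
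* A fibre over $D$ is a $\mathbf P^1$-bundle over the abelian part, with two disjoint sections glued.
* Along the double curve, $\bar J$ has local equation $xy=t^\ell$.

The canonical bundle of $\bar J$ is pulled back from $S$, since this holds on the generalized Jacobian, whose complement has codimension two. Blowing up the singular locus $(\ell-1)/2$ times gives a crepant resolution $J$. Its singular fibres are cycles of $\ell$ ruled surfaces, so $J\to S$ is a good fibration, with $\mathcal N_J=\mathbb E^\vee$.

Jacobians are self-dual, so the fourfold attached to $J$ by Proposition 3.1 is birational to $J$ over $S$. Smooth projective varieties that are birational over $S$ have isomorphic higher direct images of $\mathcal O$ [CR, Thm. 1]. This proves (1). Being locally free, these direct images commute with base change.

Mumford's relation $\lambda_1^2=2\lambda_2$ [Mum, §5] gives (2). An abelian surface with zero Frobenius on $H^1(\mathcal O)$ is superspecial [Oo]. Together with (4), this gives (3). ∎

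### 3.3. A Frobenius-stable line bundle

On the bundle $\mathbf P(\mathcal H)$ of lines in $\mathcal H$, let $0\to V\to\mathcal H\to Q\to0$ be the tautological sequence. Put $v=c_1(V)$ and $q=c_1(Q)$. Let $Z$ be the zero scheme of
$$V^p\to F^*\mathcal H\xrightarrow{\ \mathrm{Frob}\ }\mathcal H\to Q .$$
Over $s\in S$, its equation is the binary form $w\wedge\mathrm{Frob}(w)$, of degree $p+1$. The coefficients of this form are, up to sign, the four matrix entries of Frobenius, so it is nonzero. For $s\in U$ it is $w_1w_2^p-w_1^pw_2$ in a Frobenius-fixed basis. Hence $Z\to S$ is finite and flat, and is étale over $U$.

Write $c_i=c_i(\mathcal H)$. We have $v+q=c_1$ and $vq=c_2$, and $v$ has degree $-1$ on the fibres. Hence $v^2q=-c_2$ and $v^3=c_2-c_1^2$. By Lemma 3.2(2),
$$v^2\cdot Z=v^2(q-pv)=pc_1^2-(p+1)c_2=(p-1)c_2>0 .$$

Choose a component of $Z$ on which $v^2>0$, and resolve its singularities without changing it over $U$. Pull $J$ back to this surface, and rename the result $\pi:J\to S$. The base change is étale near $D$, and $\pi$ is smooth elsewhere. So we again have a good fibration satisfying Lemma 3.2. We now also have a line subbundle $V\subset\mathcal H$ with
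$$v^2>0,$$
on which Frobenius acts through a section $h\in\operatorname{Hom}(V^p,V)$ with no zeros on $U$.

### 3.4. A cover of degree $p$

For any line bundle $\mathcal L$ on $S$, the Leray sequence and the section give
$$\ker\big(H^1(J,\pi^*\mathcal L)\to H^1(\Sigma,\mathcal L)\big)=H^0(S,\mathcal H\otimes\mathcal L).$$
The inclusion $V\subset\mathcal H$ therefore defines a class $\xi\in H^1(J,\pi^*V^{-1})$. It vanishes on $\Sigma$, is nonzero on every fibre, and satisfies $\xi^p=h\xi$.

Let $T\to J$ be the torsor under the additive group $\pi^*V^{-1}$ with class $\xi$, and lift $\Sigma$ to $T$. The homomorphism
$$\wp:V^{-1}\to V^{-p},\qquad z\mapsto z^p-hz,$$
kills $\xi$. So there is a $\wp$-equivariant $S$-morphism $f:T\to V^{-p}$. Subtracting a section of $V^{-p}$ over $S$, we arrange that $f|_\Sigma=0$.

Put $X=f^{-1}(0)$. Locally on $J$ it is given by an equation $z^p-hz=g$. So $X\to J$ is finite and flat of degree $p$, and $X$ is projective.

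**Lemma 3.3.** *$X\to S$ is a good fibration.*

*Proof.* The cover is étale where $h\neq0$. There $X_s\to J_s$ is a $\mathbf Z/p$-torsor, connected because $\xi_s\ne0$. A connected étale cover of an abelian surface is an abelian surface. A connected étale cover of a cycle as in (G2) is another such cycle, since étale covers of a $\mathbf P^1$-bundle come from its base. This gives (G2) and the smoothness of $X$ over $U$.

If $h(s)=0$, then $J_s$ is abelian and $X_s$ is locally $z^p=g$. The local functions $g$ differ by $p$-th powers, so the $dg$ glue to a global $1$-form on $J_s$. If this form vanished, the unique $p$-th roots of the $g$ would define a section of $T_s$, contradicting $\xi_s\ne0$. A nonzero $1$-form on an abelian variety vanishes nowhere, so $X_s$ is smooth.

Thus over $S\setminus D$ the morphism $X\to S$ is smooth and projective, with a section and an abelian fibre. It is an abelian scheme by [GIT, Thm. 6.14]. Finally, $\omega_{X/J}$ is the pullback of $V^{1-p}$, which gives (G3). ∎

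Let $M$ be the derived partner of $X$ given by Proposition 3.1. We compute both Euler characteristics.

Filter the direct image of $\mathcal O_X$ on $J$ by degree in $z$. The graded pieces are $\pi^*V^i$ for $0\le i<p$. By Lemma 3.2(1) and (6),
$$\chi(\mathcal O_X)=p\,c_2(\mathcal H)=p\,vq .$$

The divisor $X\subset T$ has normal bundle $V^{-p}$, and $T\to J$ has relative tangent bundle $V^{-1}$. So $[\mathcal N_X]=[\mathcal H]+[V^{-1}]-[V^{-p}]$ in $K_0(S)$. Hence
$$\chi(\mathcal O_M)=c_2(\mathcal N_X)=\left[\frac{(1+v)(1+q)(1-v)}{1-pv}\right]_2=p\,vq+(p^2-1)v^2 .$$
Therefore $\chi(\mathcal O_M)-\chi(\mathcal O_X)=(p^2-1)v^2>0$. This proves Theorem B. ∎

## 4. Proof of Theorem C

The number $c_n$ is the Euler characteristic of Hochschild homology, so it is a derived invariant. Thus the assertion on $LW$ follows from the one on $c_1c_{n-1}$.

The characteristic zero case reduces to the other one. By Orlov's theorem, an equivalence and its inverse have Fourier–Mukai kernels. Spread out the varieties, the kernels, and the isomorphisms expressing that they are inverse, over a finitely generated $\mathbf Z$-algebra. Then specialize to characteristic $p\ge n+2$. Chern numbers do not change.

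So assume $p\ge n+2$. Put
$$L=\omega_X^{p},\qquad T=\operatorname{Spec}_X\bigoplus_{w\ge0}L^w .$$
Then $T$ is smooth of dimension $n+1<p$, and $k^*$ acts on it through the weight $w$. We compare the cyclic homology of $T$ over $k$ with its topological Hochschild homology. The use of the latter as a source of derived invariants follows [AnB].

**Step 1: the $k^*$-representations $HC_m(T)$ and $THH_m(T)$ are derived invariants of $X$.**

Let $G$ be a generator of $\operatorname{Perf}(X)$, and put $R=\operatorname{REnd}(G)$. By Serre duality, the dual bimodule $R^*$ represents the functor $-\otimes\omega_X[n]$. So $-\otimes L$ is represented by the derived tensor power $W=(R^*[-n])^{\otimes_Rp}$.

Since $T\to X$ is affine, the pullback of $G$ generates $\operatorname{Perf}(T)$. Its endomorphism dg algebra, graded by weight, is the tensor algebra
$$\bigoplus_{w\ge0}\operatorname{RHom}(G,G\otimes L^w)\simeq\bigoplus_{w\ge0}W^{\otimes_Rw}.$$
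This depends only on $R$ and $n$. A derived equivalence is Fourier–Mukai, so it takes $G$ to a generator with quasi-isomorphic endomorphism algebra. Finally, $HC$ and $THH$ are Morita invariant, and their values on $T$ agree naturally with their values on $\operatorname{Perf}(T)$ [Ke, BlM]. This proves the claim.

**Step 2: comparison with the de Rham complex.** Write $\sigma_{\le i}$ and $\tau_{\le i}$ for the stupid and canonical truncations.

Since $p>\dim T$, we can define
$$a_0\otimes\dots\otimes a_j\mapsto\frac1{j!}\,a_0\,da_1\wedge\dots\wedge da_j$$
for $j\le\dim T$, and take the zero map for larger $j$. By the Hochschild–Kostant–Rosenberg theorem, this is a quasi-isomorphism of sheaves of mixed complexes from the Hochschild complex to $(\Omega_T^*,0,d)$. Thus, equivariantly,
$$HC_m(T)\cong\bigoplus_{i\ge0}H^{2i-m}(T,\sigma_{\le i}\Omega^\bullet_T).\tag{7}$$

For $THH$ we use two results of Bhatt, Morrow and Scholze.

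* On smooth $k$-algebras, $THH$ has a functorial complete exhaustive decreasing filtration with $\operatorname{gr}^i\simeq(\tau_{\le i}\Omega^\bullet)[2i]$ for $i\ge0$. This identification is Frobenius-semilinear over $k$ [BMS, Thm. 1.12 and Cor. 8.18].
* Each $\gamma\in\mathbf Z_p^*$ acts on this filtered spectrum by an Adams operation, inducing $\gamma^i$ on $\operatorname{gr}^i$ [BMS, §9.4].

Take derived global sections on $T$. The resulting spectral sequence has finitely many terms in each degree, and its differentials have the form
$$H^j(T,\tau_{\le i}\Omega^\bullet_T)\dashrightarrow H^{j+2r+1}(T,\tau_{\le i+r}\Omega^\bullet_T),\qquad r\ge1 .$$
The Adams operations force such a differential to vanish unless $(p-1)\mid r$. In that case $2r+1\ge2p-1>2\dim T$, so it vanishes for degree reasons. Hence $THH_m(T)$ has a finite equivariant filtration with
$$\operatorname{gr}THH_m(T)\cong\bigoplus_{i\ge0}H^{2i-m}(T,\tau_{\le i}\Omega^\bullet_T).\tag{8}$$
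By semilinearity, weight $1$ on the left corresponds to weight $p$ on the right.

Distinct weights give distinct characters of $k^*$, and the multiplicity of a character can be read from any such filtration. So by Step 1, the dimensions of the weight $p$ parts of the right sides of (7) and (8) are derived invariants of $X$.

**Step 3: the weight $p$ part.** Choose local generators $t$ of $L$ that are $p$-th powers of local generators of $\omega_X$. Then $dt/t$ is independent of the choice. A form of weight $p$ on $T$ is uniquely $t^p\theta+t^p\frac{dt}t\wedge\theta'$, with $\theta,\theta'$ forms on $X$, and $d(t^p)=0$. So the weight $p$ part of $\Omega_T^\bullet$, as a complex of sheaves on $X$, is
$$K\oplus K[-1],\qquad K=(\Omega_X^\bullet\otimes L^p,\nabla^{\rm can}).$$

Define finite numbers
$$\alpha_m=\sum_{i\ge0}\dim H^{2i-m}(X,\sigma_{\le i}K),\qquad\beta_m=\sum_{i\ge0}\dim H^{2i-m}(X,\tau_{\le i}K).$$
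The invariants of Step 2 are $\alpha_m+\alpha_{m-1}$ and $\beta_m+\beta_{m-1}$. Since $\alpha_m=\beta_m=0$ for $m\ll0$, every $\alpha_m$ and $\beta_m$ is a derived invariant.

**Step 4: Riemann–Roch.** Let $\mathcal B^i\subset K^i$ be the sheaf of boundaries, which is coherent on the Frobenius twist of $X$. The quotient $\sigma_{\le i}K/\tau_{\le i}K$ is $\mathcal B^{i+1}[-i]$, and it is zero for $i\ge n$. So
$$I=\sum_m(-1)^m(\alpha_m-\beta_m)=\sum_i(-1)^i\chi(\mathcal B^{i+1})$$
is a finite sum and a derived invariant.

The Cartier isomorphism identifies the $i$-th cohomology sheaf of $K$ with $\Omega^i_X\otimes L$, up to Frobenius twist. Therefore
$$\chi(\Omega^i_X\otimes L^p)-\chi(\Omega^i_X\otimes L)=\chi(\mathcal B^i)+\chi(\mathcal B^{i+1}).$$
Multiply by $(-1)^ii$ and sum over $i$. The right side becomes $-I$. To evaluate the left side, use the Chern roots $x_j$ of $X$:
$$\sum_i(-1)^ii\operatorname{ch}(\Omega_X^i)\operatorname{td}(X)=\frac{d}{du}\Big|_{u=1}\prod_j\frac{x_j(1-ue^{-x_j})}{1-e^{-x_j}}=-c_{n-1}+\frac n2c_n .$$
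So the left side is $-(p-1)\,c_1(L)\,c_{n-1}$. Since $c_1(L)=-p\,c_1$, we obtain
$$I=-p(p-1)\,c_1c_{n-1}.$$
This is an equality of integers, and it proves Theorem C. ∎

## 5. The classification and the corollaries

**Proof of Theorem D.** Let $W_n$ be the space of rational arrays $\delta$ that satisfy Serre duality and are killed by $h^{0,0}$, all the $hh_m$, and $LW$. By Theorem C and the invariance of the $hh_m$, the difference $h_X-h_Y$ of any derived equivalent pair lies in $W_n$. We must show that these differences span $W_n$.

For $\delta\in W_n$, put $g_\delta(t)=\delta(-t,-1)$. The function
$$e^{-ns/2}g_\delta(e^s)=\sum(-1)^{i+j}\delta^{i,j}e^{(i-n/2)s}$$
is even by Serre duality. Its value at $0$ is $\sum(-1)^mhh_m(\delta)=0$, and its second derivative there is $LW(\delta)=0$. So $(1-t)^4$ divides $g_\delta$.

The kernel of $\delta\mapsto g_\delta$ is $\Lambda_n\otimes\mathbf Q$, which is spanned by differences by Theorem A. For $n=3$ we have $g_\delta=0$ for degree reasons, and we are done.

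Let $n\ge4$ and $d=n-4$. Then $g_\delta=(1-t)^4g$, where $t^dg(1/t)=g(t)$. The pair of fourfolds from Theorem B has its difference in $W_4$. Its polynomial is therefore $c(1-t)^4$, where $c=\chi(\mathcal O_M)-\chi(\mathcal O_X)\ne0$. Multiplying this pair by $(\mathbf P^1)^{d-2r}\times(\mathbf P^2)^r$ gives derived equivalent pairs with polynomials
$$c(1-t)^4(1+t)^{d-2r}(1+t+t^2)^r,\qquad0\le r\le d/2 .$$
Since $1+t+t^2=(1+t)^2-t$, these span all possible $g_\delta$. Hence the differences span $W_n$. ∎

**Proof of Corollary 1.** (a) For $n=3$, expanding (1) gives the displayed matrix, and Theorem A realizes it. Conversely, for $p\ge3$ every difference lies in $\Lambda_3$, by [AV] and [AnB, Thm. 5.33]. This lattice has rank $2$, so there are exactly $16-2=14$ relations.

(b) The four corner numbers are invariant, since $h^{0,0}=1$ and $h^{n,0}=\dim HH_n$.

Suppose that $h^{i_0,j_0}$ is invariant. Let $\phi$ be the indicator function of $\{(i_0,j_0),(n-i_0,n-j_0)\}$. By Theorem A, $\phi$ annihilates $\Lambda_n$. Since $\phi$ is symmetric under Serre duality, the equations of $\Lambda_n$ give functions $f,g$ with
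$$(-1)^{i+j}\phi(i,j)=f(i-j)+g(i)\qquad\text{for }(i,j)\ne(0,0),(n,n).$$

Choose $m\in\{1,2\}$ different from $|i_0-j_0|$. Then $\phi$ vanishes on the diagonals $i-j=\pm m$, so $g$ is constant on $[m,n]$ and on $[0,n-m]$. These intervals overlap because $n\ge4$. Thus $\phi$ is constant along each diagonal, apart from the entries $(0,0)$ and $(n,n)$.

This is impossible unless $(i_0,j_0)$ is a corner. If $0<|i_0-j_0|<n$, its diagonal has at least two entries, and only one lies in the support of $\phi$. If $0<i_0=j_0<n$, the main diagonal has at least three interior entries, and at most two lie in the support. ∎

**Proof of Corollary 2.** By [Ab2, Thm. 2], derived equivalent complex fivefolds have the same
$$h^{1,0},\ h^{3,0},\ h^{4,0},\ h^{5,0},\ h^{4,1},\ h^{2,1},\ h^{3,2},\quad h^{2,0}+h^{3,1},\quad h^{1,1}+h^{2,2}.$$
By [Ab3, Thm. 1] they have the same $h^{2,0}$. By Hodge symmetry and Serre duality, the only possible differences are therefore
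$$\delta^{1,1}=\delta^{4,4}=u,\qquad\delta^{2,2}=\delta^{3,3}=-u .$$
As in Abuaf's treatment of the case $\omega_X\cong\mathcal O_X$, we conclude with $LW$. Theorem C gives $0=LW(\delta)=\frac92u-\frac12u$, so $u=0$. ∎
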